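\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbf B}
\newcommand{\Sig}{\mathbf S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Schemes of arbitrary order for rough equations]{Schemes of arbitrary order for rough differential and parabolic equations with fractional noise}
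\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the iterated integrals of a multidimensional fractional Brownian motion over $M$ consecutive intervals can be sampled jointly, up to any fixed level, with Wasserstein error $O(M^{-K})$ in $O(M^{1+\delta})$ operations. Here $K,\delta>0$ are arbitrary and the Hurst index is any $H\in(1/4,1)$. This yields implementable schemes of arbitrary order for rough differential equations, with no ellipticity or commutativity assumption, and fully discrete schemes of arbitrary order for rough parabolic equations on the torus. The usual schemes, based on increments, stop at the order $2H-1/2$. For the Dirichlet problem on an interval we obtain every order below $H$.
\end{abstract}

\subjclass[2020]{60H35, 60L20, 60H15, 60G22}
\keywords{Rough paths; fractional Brownian motion; stochastic PDEs; coupling; cubature}

\maketitle

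\section{Introduction}

Let $B=(B^1,\dots,B^m)$ be a fractional Brownian motion (fBm) with Hurst index $H>1/4$, and set $B^0_t=t$. This paper is concerned with the simulation of the rough differential equation
\begin{equation}\label{rde}
y_0\in\R^e,\qquad dy_t=\sum_{i=0}^m V_i(y_t)\,dB^i_t,\qquad t\in[0,1],
\end{equation}
and of its parabolic counterpart \cite{DGT,Deya1,DF}
\begin{equation}\label{pde}
u_0=\psi,\qquad du_t=Au_t\,dt+\sum_{i=0}^m f_i(\cdot,u_t)\,dB^i_t,\qquad t\in[0,1].
\end{equation}
Rough paths theory provides Taylor schemes of every order for (\ref{rde}). Their input is the family of iterated integrals of $B$ over the steps of the grid, and the difficulty is to simulate this input.

Deya, Neuenkirch and Tindel \cite{DNT} avoided the difficulty by replacing $B$ with its linear interpolation. Deya \cite{Deya2}, whose work is our starting point, did the same for (\ref{pde}) in space dimension one with $H>1/3$, and raised the questions of the best rate, of higher dimensions and of rougher noise. For (\ref{rde}) and $H\le1/2$, schemes based on $M$ increments are now well understood. They converge at every order below $2H-1/2$ \cite{FR,BFRS,Huang}, and this order cannot be improved for them \cite{NTU,LT,AN}. For $H>1/3$, the weak order obtained in \cite{LLT} is essentially $4H-1$. For $H\ge1/2$, it is known that no method using $M$ equidistant values of $B$ approximates the L\'evy area at a better order than $2H-1/2$ \cite{CC,NS}. The resulting cost $\ep^{-1/(2H-1/2)}$ of the accuracy $\ep$ equals $\ep^{-10}$ for $H=0.3$, and its exponent is unbounded as $H\downarrow1/4$.

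A simulation does not have to start from values of a given path $B$. It is enough that its output can be \emph{coupled} with a fBm so that the error is small. For Brownian motion this point of view was developed by Wiktorsson \cite{Wik}, Davie \cite{Davie1,Davie2} and Flint and Lyons \cite{FL}. It gives orders close to one in general, and higher orders under a non-degeneracy condition on the vector fields. These arguments rely on the independence of the increments. We will show that, in this sense, there is no order barrier for any $H>1/4$. The construction has three key points.

\begin{itemize}
\item Up to a negligible error, $B$ is a linear image of a Gaussian Markov process whose dimension is a power of $\log M$. Approximations of this type go back to Carmona and Coutin \cite{CaCo}; see also \cite{BB}.
\item Each time step is cut into about $M^{\delta/2}$ cells, and the Markov process is simulated exactly at their endpoints. Its bridge inside a cell is replaced with a draw from a finite table having the right moments, as in cubature on Wiener space \cite{LV}. The table is built by repeated doubling and recombination \cite{LL}, in polylogarithmic time.
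\item Matching moments normally gives only a weak error bound. But the iterated integrals over a step have a non-degenerate law, whatever the equation to be solved, and this can be seen using perturbations of the path supported in that step. We deduce a bound in total variation for the \emph{joint} law over all the steps. For the marginals of a Markov chain, a passage from weak bounds to total variation is found in \cite{BR}.
\end{itemize}

We count as one operation an arithmetic operation or comparison of real numbers, an evaluation of an elementary function or of a derivative of a coefficient, and a draw of a uniform or standard normal variable. All precomputations depending on $M$ are included in the cost of the noise. Set $t_k=k/M$, and let $\BB_{s,t}$ be the collection of the iterated integrals of $(B^0,\dots,B^m)$ over $[s,t]$ up to a level $L\ge2$.

\begin{theorem}[Sampling of the iterated integrals]\label{thm:main}
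Let $H\in(1/4,1)$, $m\ge1$, $L\ge2$, $p\ge1$, $K>0$ and $\delta\in(0,1]$. If its parameter $Q$ is large enough, the algorithm of Subsection \ref{ss:algo} produces, for every $M\ge2$ and in at most $CM^{1+\delta}$ operations, random variables $\hat g_1,\dots,\hat g_M$ that can be coupled with $B$ so that
\begin{equation}\label{main}
\Big\lVert\max_{1\le k\le M}|\hat g_k-\BB_{t_{k-1},t_k}|\Big\rVert_{L^p}\le CM^{-K}.
\end{equation}
Neither $Q$ nor $C$ depends on $M$.
\end{theorem}

\begin{corollary}[Differential equations]\label{cor:rde}
Let $H\in(1/4,1)$, and let the $V_i$ be bounded with bounded derivatives of all orders. For all $p,K,\delta$ as above, one can choose $L$ and $Q$ so that the scheme (\ref{sch:rde}) costs $O(M^{1+\delta})$ operations and, under the coupling of Theorem \ref{thm:main},
\[
\Big\lVert\max_{k\le M}|y_{t_k}-\hat y_k|\Big\rVert_{L^p}\le CM^{-K}.
\]
\end{corollary}

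Thus, for every $\delta>0$, the law of $y_1$ can be sampled with Wasserstein error $\ep$ in $O(\ep^{-\delta})$ operations. For Lipschitz $\varphi$, the plain Monte Carlo method then computes $\E\varphi(y_1)$ with root mean square error $\ep$ in $O(\ep^{-2-\delta})$ operations. In the multilevel bounds of \cite{BFRS}, the exponent is unbounded as $H\downarrow1/4$.

For the parabolic equation we consider two settings.

\medskip
\noindent\textbf{Hypothesis (P):} \emph{$A=\operatorname{div}(a\nabla)+c$ is a uniformly elliptic operator with smooth coefficients on the torus $\T^d$, $d\ge1$. Moreover $f_i\in C_b^\infty(\T^d\times\R)$ and $\psi\in C^\infty(\T^d)$.}

\medskip
\noindent\textbf{Hypothesis (D):} \emph{$A=\partial_\xi(a\partial_\xi)+c$ on $(0,1)$ with Dirichlet boundary conditions, where $a\in C^1([0,1])$ is positive and $c\in C([0,1])$ is nonpositive. Moreover $f_i\in C_b^\infty(\R)$ and $\psi\in L^\infty(0,1)$.}

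\medskip
In both settings, $u$ is the limit of the ordinary solutions driven by the dyadic linear interpolations of $B$; its existence is addressed in Sections \ref{s:per} and \ref{s:dir}. In the operation count below, the Fourier matrix of $A$ is regarded as given.

\begin{theorem}[Periodic case]\label{thm:per}
Let $H\in(1/4,1)$ and assume \textup{(P)}. Fix $K>0$, $\delta\in(0,1]$ and an integer $s>d/2+1$. One can choose $L$ and $Q$ so that the fully discrete scheme (\ref{sch:per}) costs $O(M^{1+\delta})$ operations, and its outputs for all $M\ge2$ can be coupled with one fBm so that
\[
\max_{k\le M}\norm{u_{t_k}-\hat u_k}_{H^s}\le C_\omega M^{-K},
\]
where $C_\omega$ is almost surely finite and does not depend on $M$.
\end{theorem}

\begin{theorem}[Dirichlet case]\label{thm:dir}
Let $1/4<\ga<H\le1/2$, $\delta\in(0,1]$, and assume \textup{(D)}. One can choose $L$ and $Q$ so that the Galerkin scheme (\ref{sch:dir}) satisfies, in the same sense,
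\[
\max_{k\le M}\norm{u_{t_k}-\hat u_k}_{L^\infty}\le C_\omega M^{-\ga}.
\]
\end{theorem}

To our knowledge, Theorem \ref{thm:main} and Corollary \ref{cor:rde} are new even for $H=1/2$. A few comments on their scope are in order.

\begin{remark}
There is no conflict with the lower bounds quoted above, because the $\hat g_k$ are not computed from observations of $B$. The algorithm produces approximate samples of the solution. It does not approximate the solution along a prescribed path, and the coupling is not claimed to be adapted.
\end{remark}

\begin{remark}
These are asymptotic results in exact arithmetic. The constants and the powers of $\log M$ given by the proof grow quickly with $L$, $K$ and $1/\delta$, and we make no claim about performance for moderate $M$. As in \cite{Deya2}, we do not prove that $C_\omega$ is integrable.
\end{remark}

\begin{remark}
Theorem \ref{thm:dir} deals with the equation of \cite{Deya2}, with no compatibility condition at the boundary. Its order exceeds $2H-1/2$ when $H<1/2$ and $\ga$ is close to $H$. We do not obtain arbitrary order in that generality. If $A$ is the Dirichlet Laplacian on a cube, the $f_i$ are odd functions of $u$ alone and $\psi$ has a smooth odd extension, then Theorem \ref{thm:per} applies by reflection.
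\end{remark}

Section \ref{s:set} describes the algorithm and the schemes. Section \ref{s:samp} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:rde}. The periodic and Dirichlet cases occupy Sections \ref{s:per} and \ref{s:dir}. Two technical lemmas are proved in Appendix A, and Appendix B constructs the table and counts the operations.

\section{Settings and schemes}\label{s:set}

\subsection{Tools of rough paths theory}

Let $T^L$ be the tensor algebra over $\R^{1+m}$ truncated at level $L$, with its Euclidean norm. Let $\fg$ be the Lie algebra generated by the basis vectors $e_0,\dots,e_m$, and set
\[
G=\exp\fg,\qquad \fh=[\fg,\fg],\qquad D=\dim\fh,
\]
so that $\fg=\R^{1+m}\oplus\fh$. We identify $\R^m$ with the span of $e_1,\dots,e_m$. For an absolutely continuous path $y$ in $\R^m$, we denote by $\Sig_{s,t}(y)\in G$ the signature of $r\mapsto(r,y_r)$ over $[s,t]$. It is defined by $\Sig_{s,s}=1$ and $\partial_t\Sig_{s,t}=\Sig_{s,t}(e_0+\dot y_t)$, and it satisfies $\Sig_{s,t}=\Sig_{s,r}\Sig_{r,t}$. We write $y^\eta$ for the linear interpolation of $y$ on $\eta\mathbb Z$.

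We use the following two known results. In the first one, the time coordinate is added by Young integration \cite[Section 9.4]{FV}.

\begin{proposition}[\cite{CQ}, {\cite[Chapter 15]{FV}}, \cite{FR}]\label{prop:lift}
Let $1/4<\ga<H$. As $\eta\to0$ along the powers of $1/2$, $\Sig(B^\eta)$ converges almost surely to $\BB$ in the $\ga$-H\"older rough path topology. The H\"older norm of $\BB$ has moments of all orders, and there is $c>0$ such that for every $p$,
\[
\sup_{0\le s<t\le1}\norm{\Sig_{s,t}(B^\eta)-\BB_{s,t}}_{L^p}\le C_p\eta^c.
\]
The lift $\BB$ inherits the scaling property and the stationarity of the increments of $B$.
\end{proposition}

For vector fields $V=(V_0,\dots,V_m)$, viewed as differential operators, the Taylor step is
\[
\cE_V(y,g)=y+\sum_{k=1}^L\sum_{i_1,\dots,i_k=0}^m(V_{i_1}\cdots V_{i_k}\id)(y)\,g^{i_1\dots i_k},\qquad g\in G.
\]

\begin{proposition}[\cite{Lyons,BGLY}, {\cite[Chapters 10 and 11]{FV}}]\label{prop:flow}
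Let $V_0,\dots,V_m$ be vector fields on a Banach space, bounded with all their derivatives on the ball of radius $R+1$. Let $\mathbf x$ be a geometric rough path whose homogeneous $1/\ga$-variation norm on $[s,t]$ is $\varpi$. If $\varpi\le\varpi_0$, the flow $\pi_{t,s}$ of $dy=\sum V_i(y)\,d\mathbf x^i$ satisfies, on the ball of radius $R$,
\[
\norm{\pi_{t,s}-\id}_{C^3}\le C\varpi,\qquad |\pi_{t,s}(y)-\cE_V(y,\mathbf x_{s,t})|\le C\varpi^{L+1}.
\]
The constants $\varpi_0,C$ depend on $m,\ga,L,R$ and on finitely many of the bounds on $V$, but not on the space. If the bounds hold on the whole space, so do the estimates, and the second one needs no restriction on $\varpi$.
\end{proposition}

The bounds on the derivatives come from the variational equations. Conjugating by $\pi$ and using Gronwall's lemma, we see that the flow remains uniformly Lipschitz on a slightly smaller ball after adding a time-dependent drift whose supremum and Lipschitz constant are small compared with $1/(t-s)$.

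\subsection{The sampling algorithm}\label{ss:algo}

By scaling, we may work on $[0,M]$ with steps of length one, which we call \emph{blocks}. Let $Q$ be an even integer, let $J$ be the smallest power of two with $J\ge M^{\delta/2}$, and set
\[
\ell=\lceil(\log M)^2\rceil,\qquad\rho=\lceil(\log M)^3\rceil,\qquad\eta=2^{-\ell}/J.
\]
The intervals $[(j-1)/J,j/J]$ are called \emph{cells}. The very fine grid $\eta\mathbb Z$ is never simulated.

For integers $|i|\le\rho^2$, set
\[
\la_i=e^{i/\rho},\qquad w_i=\frac{H\la_i^{-2H}}{\rho\,\Gamma(2-2H)}.
\]
Let $U^i$ be independent stationary solutions in $\R^m$ of
\[
d\dot U^i=-(\la_i^2U^i+2\la_i\dot U^i)\,dt+2\la_i^{3/2}\,dW^i,
\]
where the $W^i$ are Brownian motions. Each coordinate of $U^i$ has covariance function $(1+\la_i|t|)e^{-\la_i|t|}$. The process $Z=(U^i,\dot U^i)_i$ is a Gaussian Markov process in $\R^n$, with $n=2m(2\rho^2+1)$. Our substitute for $B$ is its linear image
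\[
Y_t=\Sigma Z_t:=\sum_i\sqrt{w_i}\,U^i_t .
\]

Given $Z_0=z$ and $Z_{2^{j+1}\eta}=z'$, the midpoint $Z_{2^j\eta}$ has the law of $a_j(z,z')+b_j\zeta$. Here $a_j,b_j$ are linear maps and $\zeta$ is standard Gaussian in $\R^n$. Let $\mathcal P$ be the vector space of polynomial maps $\R^n\times\R^n\to T^L$ whose component of level $k$ has degree at most $k$. Define random elements of $\mathcal P$ by
\begin{equation}\label{rec}
\begin{aligned}
F_0(z,z')&=\exp(\eta e_0+\Sigma z'-\Sigma z),\\
F_{j+1}(z,z')&=F_j(z,v)\,F_j'(v,z'),\qquad v=a_j(z,z')+b_j\zeta,
\end{aligned}
\end{equation}
where $F_j,F_j',\zeta$ are independent and $F_j'$ is a copy of $F_j$. Then $F_\ell(z,z')$ has the conditional law of $\Sig_{0,1/J}(Y^\eta)$ given $Z_0=z$ and $Z_{1/J}=z'$.

Call $F\in\mathcal P$ \emph{admissible} if it is the value of $F_\ell$ for some choice of the $2^\ell-1$ vectors $\zeta$ involved. In that case $F(z,z')$ is the signature of the linear interpolation on $\eta\mathbb Z$ of
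\begin{equation}\label{adm}
t\longmapsto\E[Y_t\mid Z_0=z,\ Z_{1/J}=z']+\beta_t ,
\end{equation}
where $\beta$ does not depend on $(z,z')$ and vanishes at $0$ and $1/J$.

\begin{lemma}\label{lem:table}
In $O(\rho^C)$ operations, with $C=C(m,L,Q)$, one can compute a probability measure $\cT$ on $\mathcal P$ with $O(\rho^C)$ atoms, all admissible, whose moments up to order $Q$ are those of $F_\ell$.
\end{lemma}

\begin{proof}
See Appendix B.
\end{proof}

\noindent\textbf{Algorithm.}
\begin{enumerate}
\item Compute the table $\cT$.
\item Simulate the Gaussian Markov chain $(Z_{j/J})_{0\le j\le MJ}$.
\item Draw $F^1,\dots,F^{MJ}$ from $\cT$, independently of each other and of the chain.
\item For $k\le M$, form the ordered product
\begin{equation}\label{prod}
g_k=\prod_{j=(k-1)J+1}^{kJ}F^j(Z_{(j-1)/J},Z_{j/J}).
\end{equation}
\item Return the image $\hat g_k$ of $g_k$ under the dilation $e_0\mapsto M^{-1}e_0$, $e_i\mapsto M^{-H}e_i$ ($i\ge1$).
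\end{enumerate}

\subsection{Schemes}

For (\ref{rde}), we set
\begin{equation}\label{sch:rde}
\hat y_0=y_0,\qquad\hat y_k=\cE_V(\hat y_{k-1},\hat g_k).
\end{equation}

Under (P), let $E_N$ be the space of real trigonometric polynomials with frequencies in $[-N,N]^d$. Let $P_N$ be the orthogonal projection on $E_N$, and $I_N$ the trigonometric interpolation at $(2N+1)^d$ equidistant points. Define vector fields on $E_N$ by
\[
V_0^N(y)=P_NAy+I_Nf_0(\cdot,y),\qquad V_i^N(y)=I_Nf_i(\cdot,y)\quad(i\ge1).
\]
With $N=\lceil M^{\delta/(4d)}\rceil$, the scheme is
\begin{equation}\label{sch:per}
\hat u_0=I_N\psi,\qquad\hat u_k=\cE_{V^N}(\hat u_{k-1},\hat g_k).
\end{equation}

Under (D), let $S_t=e^{tA}$, and let $P_N$ be the projection on the first $N$ eigenfunctions of $A$, as in \cite{Deya2}. With $N=\lceil M^{1/2+\delta}\rceil$, the scheme is
\begin{equation}\label{sch:dir}
\hat u_0=\psi,\qquad\hat u_k(\xi)=\cE_f\big((S_{1/M}P_N\hat u_{k-1})(\xi),\hat g_k\big).
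\end{equation}

\section{Sampling of the iterated integrals}\label{s:samp}

Constants in this section never depend on $M$, and we may assume that $M$ is large.

\subsection{The Markovian approximation}

\begin{proposition}\label{prop:markov}
There is a coupling of $Y$ and $B$ on $[0,M]$ such that for all $p,K$ and all $s<t$ in a common block,
\[
\norm{\Sig_{s,t}(Y^\eta)-\BB_{s,t}}_{L^p}\le C_{p,K}M^{-K}.
\]
\end{proposition}

\begin{proof}
Set $\vartheta(z)=1-(1+z)e^{-z}$. An integration by parts gives
\[
t^{2H}=\frac{2H}{\Gamma(2-2H)}\int_\R\vartheta(te^x)e^{-2Hx}\,dx .
\]
The variance of a coordinate of $Y_t-Y_0$ is $2\sum_iw_i\vartheta(\la_it)$. This is the trapezoidal rule for the above integral, with mesh $1/\rho$, restricted to $|x|\le\rho$.

We have $|\vartheta(z)|\le C\min(1,|z|^2)$ for $|\arg z|\le\pi/4$. So the integrand is analytic and decays in the strip $|\operatorname{Im}x|\le\pi/4$, with integrals at most $Ct^{2H}$ on horizontal lines. The unrestricted rule therefore has error at most $Ct^{2H}e^{-\pi^2\rho/2}$ \cite[Theorem 5.1]{TW}. The omitted terms contribute at most $C(e^{-2H\rho}+t^2e^{-(2-2H)\rho})$. Hence, for $t\le M$, the variance differs from $t^{2H}$ by at most $\ep:=CM^2e^{-c\rho}$.

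Let $n_*=M/\eta$. Let $\Gamma_1,\Gamma_2$ be the covariance matrices of the $n_*$ increments on $\eta\mathbb Z$ of one coordinate of $Y$ and of $B$. Their entries differ by at most $2\ep$, so in operator norm
\[
\norm{\Gamma_1^{1/2}-\Gamma_2^{1/2}}\le\norm{\Gamma_1-\Gamma_2}^{1/2}\le(2n_*\ep)^{1/2}.
\]
Couple the increments by applying the two square roots to the same standard Gaussian vector. In every $L^p$, the lengths of $Y^\eta$ and $B^\eta$ are then $O(n_*)$, and the length of their difference is $O(n_*^{3/2}\ep^{1/2})$. By multilinearity, their signatures differ by $O(n_*^{L+1}\ep^{1/2})$ in $L^p$.

Since $\log n_*=O((\log M)^2)$ and $\rho\ge(\log M)^3$, this is smaller than any power of $1/M$. So is $\eta^c$, and Proposition \ref{prop:lift} completes the proof.
\end{proof}

\subsection{A uniform control}

A \emph{hybrid} is obtained by running Steps (2)--(4) of the algorithm with independent maps $F^j$, each of which has either the law $\cT$ or the law of $F_\ell$. One hybrid is the algorithm itself. If all the $F^j$ have the law of $F_\ell$, then by the Markov property the factors in (\ref{prod}) have the joint law of the cell signatures of $Y^\eta$.

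For cell endpoints $s<t$ in a common block, let $X_{s,t}$ be the product of the factors in (\ref{prod}) between $s$ and $t$.

\begin{lemma}\label{lem:mom}
Uniformly over all hybrids, $\norm{X_{s,t}-1}_{L^Q}\le C|t-s|^H$.
\end{lemma}

\begin{proof}
Given the chain, $X_{s,t}$ is linear in each of the maps $F^j$ that it involves. So $|X_{s,t}-1|^Q$ is a polynomial of degree at most $Q$ in each of them, and its expectation is the same for all hybrids. For $Y^\eta$, the bound follows from Proposition \ref{prop:markov} and the scaling of $\BB$, since $t-s\ge1/J\ge1/(2M)$.
\end{proof}

\subsection{Local non-degeneracy}\label{ss:nondeg}

Fix a power of two $\kappa\ge2$, independent of $M$. Divide each block into $\kappa$ \emph{pieces} of length $\tau=1/\kappa$. In each piece we isolate finitely many Gaussian variables which move the signature of that piece in all the directions of $\fh$, and which leave the other pieces unchanged.

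\begin{lemma}\label{lem:subm}
The continuous polynomial map
\[
\Theta:W_0^{1,1}([0,\tau];\R^m)\to\fh,\qquad\Theta(y)=\log\Sig_{0,\tau}(y)-\tau e_0,
\]
has a surjective derivative at some point.
\end{lemma}

\begin{proof}
See Appendix A.
\end{proof}

We use the component $U^0$, for which $\la_0=1$ and $w_0=c/\rho$. Its Cameron--Martin space is $H^2(\R;\R^m)$, with the local scalar product
\[
\langle h,k\rangle=\tfrac14\int(\ddot h\cdot\ddot k+2\dot h\cdot\dot k+h\cdot k).
\]
For $h$ in this space, let $\mathcal W(h)$ be the associated Gaussian variable, so that $\E[\mathcal W(h)U^0_t]=h(t)$.

Let $\mathcal V_r$ be the finite-dimensional space of $C^1$ functions supported in $[0,\tau]$ which solve $(1-\partial_t^2)^2h=0$ between consecutive points of $2^{-r}\tau\mathbb Z$. For $h\in\mathcal V_r$, integration by parts shows that $\langle h,k\rangle$ depends only on the values of $(k,\dot k)$ at these points. Hence $\mathcal W(h)$ is a linear function of the values of $Z$ at these points.

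A function in $C_c^\infty(0,\tau)$ is the $H^2$ limit of its Hermite interpolants in $\mathcal V_r$, which are its orthogonal projections. Thus $\bigcup_r\mathcal V_r$ is dense in $W_0^{1,1}$. By Lemma \ref{lem:subm}, we can fix $r$, an orthonormal basis $h_1,\dots,h_\nu$ of $\mathcal V_r$, and a $D\times D$ Jacobian minor of
\begin{equation}\label{free}
\R^\nu\ni\theta\longmapsto\Theta\Big(\sum_l\theta_lh_l\Big)
\end{equation}
which is not the zero polynomial. These choices do not depend on $M$. For large $M$, the points of $2^{-r}\tau\mathbb Z$ are cell endpoints.

For a piece $I$, let $h_l^I$ be the translate of $h_l$ to $I$, and set $\theta^I_l=\mathcal W(h^I_l)$. The vectors $\theta^I$ are independent standard Gaussian vectors, and they are linear functions of the chain. Subtracting from the chain its regression on all the $\theta^I$ leaves a Gaussian vector $Z^\circ$ independent of them. The vector $\theta^I$ affects the chain only at times interior to $I$.

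By (\ref{adm}), in every hybrid the product of the cell factors over $I$ is
\begin{equation}\label{piece}
\Sig_I\Big(y+\sqrt{w_0}\sum_l\theta_l^I(h_l^I)^\eta\Big)=:\exp\big(a_I+P_I(\theta^I)\big).
\end{equation}
Here the piecewise linear path $y$, the vector $a_I\in\R^{1+m}$ and the polynomial $P_I:\R^\nu\to\fh$ depend only on $Z^\circ$ and on the maps $F^j$ of the cells of $I$. The degree of $P_I$ is at most $L$. Let $\fd_I$ be the Jacobian minor of $P_I$ with the indices chosen for (\ref{free}).

\begin{lemma}\label{lem:small}
For every value of $Z^\circ$, all admissible $F^j$ and all $\sigma>0$,
\[
\mathbb P_{\theta^I}\big(|\fd_I(\theta^I)|\le2\sigma\big)\le C\rho^{1/2}\sigma^{1/(DL)}.
\]
\end{lemma}

\begin{proof}
Use a basis of $\fh$ made of iterated brackets of the $e_i$. Let $d_\alpha\in\{1,\dots,L\}$ be the number of letters other than $e_0$ in the bracket of index $\alpha$. The coordinate $\alpha$ of the logarithm of the signature is a homogeneous polynomial of degree $d_\alpha$ in the path. So the coordinate $\alpha$ of $P_I$ has degree at most $d_\alpha$, and its part of degree $d_\alpha$ is $w_0^{d_\alpha/2}\Theta_\alpha(\sum\theta_lh_l^\eta)$, whatever the path $y$.

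It follows that the part of $\fd_I$ of degree $\sum(d_\alpha-1)$ equals $w_0^{\sum d_\alpha/2}$ times the chosen minor of (\ref{free}), with $h_l^\eta$ in place of $h_l$. Now $h_l^\eta\to h_l$ in $W^{1,1}$ as $M\to\infty$. Hence some coefficient of $\fd_I$ has modulus at least $c\rho^{-DL/2}$, with $c>0$ deterministic. By equivalence of norms on polynomials, the same lower bound holds for the Gaussian $L^2$ norm of $\fd_I$.

The Carbery--Wright inequality \cite{CW} states that $\mathbb P(|\fd|\le\ep\norm{\fd}_{L^2})\le Ck\ep^{1/k}$ for a nonzero polynomial $\fd$ of degree at most $k$ in Gaussian variables. We apply it with $k=DL$.
\end{proof}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Where the minor is not small, multiplication by the signature of a piece has a smoothing effect.

\begin{lemma}\label{lem:smooth}
There is $b=b(m,L)\ge1$ with the following property. Let $\theta$ be standard Gaussian in $\R^\nu$, let $P:\R^\nu\to\fh$ be a polynomial of degree at most $L$, and let $\fd$ be a $D\times D$ Jacobian minor of $P$. Let $a\in\R^{1+m}$ and $g=\exp(a+P(\theta))$. Suppose that $|a|$ and the coefficients of $P$ are bounded by $\Lambda\ge1$. Then for every smooth compactly supported $\varphi:G\to[-1,1]$, every $\sigma\in(0,1)$ and every integer $q\ge1$, there is a polynomial $T$ on $\fh$ of degree less than $q$ such that
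\[
\big|\E[\chi(\fd(\theta)/\sigma)\,\varphi(ge^z)]-T(z)\big|\le C_{q,\nu}(\Lambda/\sigma)^{bq}|z|^q,\qquad z\in\fh .
\]
The same holds with $e^zg$ in place of $ge^z$.
\end{lemma}

\begin{proof}
See Appendix A. It matters below that $b$ depends on neither $q$ nor $\nu$.
\end{proof}

\subsection{Replacement of the cells}

We now change one cell at a time, as in Lindeberg's proof of the central limit theorem.

\begin{proposition}\label{prop:tv}
For every $K_1>0$ and every large enough $Q$, the laws of $(g_k)_{k\le M}$ and of $(\Sig_{k-1,k}(Y^\eta))_{k\le M}$ are within $CM^{-K_1}$ in total variation.
\end{proposition}

\begin{proof}
Let $\Xi:G^M\to[-1,1]$ be smooth and compactly supported. Consider two hybrids which differ in a single cell. We realize them with the same chain and the same maps in all other cells, and with maps $F$ and $F'$ in the distinguished cell. Let $\Delta$ be the difference of the two values of $\Xi$. Set $\sigma=J^{-H/(2b)}$.

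\smallskip
\emph{Step 1: choice of a piece.} In the block of the distinguished cell, at least $\kappa/2$ pieces lie on the same side of the piece which contains that cell. Suppose that they lie on the left; the other case is symmetric. Label $\kappa/2$ of them by $i=1,\dots,\kappa/2$, and set $\chi_i=\chi(\fd_i(\theta^i)/\sigma)$. These variables do not involve $F$ or $F'$. We insert in $\E\Delta$ the identity
\begin{equation}\label{unity}
1=\prod_i(1-\chi_i)+\sum_i\chi_i\prod_{i'<i}(1-\chi_{i'}).
\end{equation}
Given $Z^\circ$ and the maps, the $\chi_i$ are independent. By Lemma \ref{lem:small}, the first term of (\ref{unity}) contributes at most
\begin{equation}\label{bad}
C\big(\rho^{1/2}\sigma^{1/(DL)}\big)^{\kappa/2}.
\end{equation}

\smallskip
\emph{Step 2: the term of index $i$.} The factors of the distinguished cell in the two hybrids have the same first level $a$, by (\ref{adm}). We may thus write them as $e^ze^a$ and $e^{z'}e^a$, with $z,z'\in\fh$. Given the chain, $z$ is a polynomial of degree at most $L$ in $F$, and $z'$ is the same polynomial in $F'$.

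Let $g$ be the signature (\ref{piece}) of the piece $i$. The signature of the block in the first hybrid has the form
\[
A_1\,g\,A_2\,e^ze^a\,A_3=A_1\,\big(g\,e^{\Ad_{A_2}z}\big)\,A_2e^aA_3,
\]
where $A_1,A_2,A_3$ are products of other cell factors. Since $\fh$ is an ideal, $\Ad_{A_2}z\in\fh$.

Condition on all the independent variables other than $\theta^i$, $F$ and $F'$. This fixes $A_1,A_2,A_3,a$, the other blocks, the polynomial $P_i$, the vector $a_i$ and the $\chi_{i'}$ for $i'\ne i$. It also fixes the values of the chain at the ends of the distinguished cell, so that $z$ and $z'$ are independent of $\theta^i$.

Integrate in $\theta^i$ and apply Lemma \ref{lem:smooth}. The polynomial $T$ is the same for both hybrids. If $Q\ge qL$, then $T(\Ad_{A_2}z)$ and $T(\Ad_{A_2}z')$ have the same conditional expectation, by Lemma \ref{lem:table}. The term of index $i$ therefore contributes at most
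\begin{equation}\label{good}
C\sigma^{-bq}\,\E\big[\Lambda^{bq}\,\norm{\Ad_{A_2}}^q\,(|z|^q+|z'|^q)\big],
\end{equation}
where $\Lambda$ is $1+|a_i|$ plus the largest modulus of a coefficient of $P_i$.

By equivalence of norms on polynomials, $\Lambda^k\le C_k\E_{\theta^i}(1+|\log g|)^k$ for every $k\ge1$. Moreover $\log g$ is a polynomial in $g$, $\Ad_{A_2}$ is a polynomial in $A_2$, and $z$ is a polynomial in $e^ze^a-1$ with no constant term. If $Q$ is large in terms of $q,m,L$, then Lemma \ref{lem:mom} and H\"older's inequality bound (\ref{good}) by
\[
C\sigma^{-bq}J^{-Hq}=CJ^{-Hq/2}.
\]

\smallskip
\emph{Step 3: summation.} We pass from one extreme hybrid to the other in $MJ$ replacements. By (\ref{bad}) and Step 2, the total variation distance is at most
\[
CMJ\Big\{\big(\rho^{1/2}J^{-H/(2bDL)}\big)^{\kappa/2}+J^{-Hq/2}\Big\}.
\]
Recall that $J\ge M^{\delta/2}$ and that $\rho$ is polylogarithmic in $M$. It remains to choose $\kappa$ and $q$ large, and then $Q$.
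\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $K_1=2p(K+1)$ and $Q\ge2p$ large enough for Proposition \ref{prop:tv}. We can couple $(g_k)$ with $Y$ so that $g_k=\Sig_{k-1,k}(Y^\eta)$ for all $k$, outside an event of probability $CM^{-K_1}$. By Lemma \ref{lem:mom}, the maxima of both sequences are $O(M)$ in $L^{2p}$. H\"older's inequality gives
\[
\Big\lVert\max_k|g_k-\Sig_{k-1,k}(Y^\eta)|\Big\rVert_{L^p}\le CM^{-K}.
\]
Glue this coupling with that of Proposition \ref{prop:markov}, used with the exponent $K+1$. The final dilation is a contraction, and it maps $(\BB_{k-1,k})_k$ to the iterated integrals of a fBm on $[0,1]$ over the intervals $[t_{k-1},t_k]$. This proves (\ref{main}). The operations are counted in Appendix B.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rde}]
Let $\pi$ be the flow of (\ref{rde}), and let $\Lambda_*$ be the supremum over $s<t$ of the Lipschitz constants of $\pi_{t,s}$. By the estimates of Cass, Litterer and Lyons \cite{CLL}, which are uniform in the starting point (see also \cite{BFRS}), $\Lambda_*$ has moments of all orders. A telescopic sum and Proposition \ref{prop:flow} give
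\begin{align*}
\max_k|y_{t_k}-\hat y_k|&\le\Lambda_*\sum_{k=1}^M|\pi_{t_k,t_{k-1}}(\hat y_{k-1})-\cE_V(\hat y_{k-1},\hat g_k)|\\
&\le C\Lambda_*M\Big\{\norm{\BB}_\ga^{L+1}M^{-(L+1)\ga}+\max_k|\hat g_k-\BB_{t_{k-1},t_k}|\Big\},
\end{align*}
where $\norm{\BB}_\ga$ is the homogeneous H\"older norm and $1/4<\ga<H$. Choose $(L+1)\ga\ge K+1$ and apply Theorem \ref{thm:main} with $2p$ and $K+1$.
\end{proof}

For the parabolic equation we need an almost sure version of (\ref{main}). Given $K'$, apply Theorem \ref{thm:main} with $p=1$ and the exponent $K'+2$, and take the outputs for different $M$ conditionally independent given $B$. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{as}
\max_k|\hat g_k-\BB_{t_{k-1},t_k}|\le M^{-K'}\qquad\text{for all large }M.
\end{equation}

\section{Periodic case}\label{s:per}

We assume (P), fix $\ga\in(1/4,H)$ with $\ga\le1/2$, and work with one sample of $\BB$. Constants may depend on this sample, but not on $M$ or $N$. We write $\norm{\cdot}_\sigma$ for the norm of $H^\sigma(\T^d)$ and $f_i(u)$ for $f_i(\cdot,u)$.

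\subsection{Previous results}

The solution is constructed by the usual flow transformation; see for instance \cite{DF}. Let $\phi_t(\xi,\cdot)$ be the flow of the scalar equation $dy=\sum f_i(\xi,y)\,dB^i$. Then $u_t(\xi)=\phi_t(\xi,v_t(\xi))$, where
\[
\partial_tv=\frac{A[\phi_t(\cdot,v)]}{\partial_y\phi_t(\cdot,v)}=\operatorname{div}(a\nabla v)+G_t(\xi,v,\nabla v),\qquad v_0=\psi .
\]
The function $G$ is H\"older continuous in $t$, smooth in the other variables, and bounded by $C(1+|v|+|\nabla v|^2)$. The maximum principle bounds $v$. The classical theory of scalar equations with quadratic growth \cite[Chapter V]{LSU} then gives a unique global solution with bounded gradient. Differentiating the equation in $\xi$, we obtain $\sup_t\norm{u_t}_\sigma<\infty$ for every $\sigma$.

These bounds are uniform when $B$ is replaced with its dyadic interpolations. By compactness and uniqueness, the corresponding ordinary solutions converge to $u$ in every $C([0,1];H^\sigma)$. The computations below may therefore be done for the interpolations and passed to the limit.

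For integers $\sigma>d/2$, the maps $u\mapsto f_i(u)$ are smooth on $H^\sigma$, with derivatives bounded on bounded sets. We also use the standard estimates
\begin{equation}\label{interp}
\norm{u-P_Nu}_\sigma+\norm{u-I_Nu}_\sigma\le CN^{-j}\norm{u}_{\sigma+j},\qquad\norm{y}_{\sigma+1}\le CN\norm{y}_\sigma,
\end{equation}
for $j\ge0$ and $y\in E_N$.

\subsection{A uniform control}

Let $\pi^N$ be the flow of the Galerkin system $dy=\sum V_i^N(y)\,dB^i$ on $E_N$.

\begin{lemma}\label{lem:stab}
If two solutions $y,\tilde y$ of the Galerkin system stay in the ball of radius $R$ of $H^{s+1}$ during $[t',t'']\subset[0,1]$, then $\norm{y_{t''}-\tilde y_{t''}}_s\le C_R\norm{y_{t'}-\tilde y_{t'}}_s$.
\end{lemma}

\begin{proof}
It is enough to consider intervals whose length is small, independently of $N$. Let $\Phi_t$ be the flow from time $t'$ of $dy=\sum I_Nf_i(y)\,dB^i$. Apply Proposition \ref{prop:flow} to $E_N$ with each of the norms $\norm{\cdot}_{s-1}$, $\norm{\cdot}_s$ and $\norm{\cdot}_{s+1}$. Given $\ep>0$, on a short enough interval $\Phi_t$ and its inverse are $\ep$-close to the identity in $C^2$ on the ball of radius $R+1$, for each of these norms.

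The path $w_t=\Phi_t^{-1}(y_t)$ solves $\dot w=\mathcal F_t(w):=D\Phi_t(w)^{-1}P_NA\Phi_t(w)$, and
\[
D\mathcal F_t(w)x=D\Phi_t(w)^{-1}\big[P_NA\,D\Phi_t(w)x-D^2\Phi_t(w)(x,\mathcal F_t(w))\big].
\]
For $\norm{w}_{s+1}\le R+1$ we have $\norm{\mathcal F_t(w)}_{s-1}\le C_R$, and hence
\[
\norm{D\mathcal F_t(w)x-P_NAx}_{s-1}\le C_R\,\ep\norm{x}_{s+1}.
\]
Set $x=w-\tilde w$, where $\tilde w_t=\Phi_t^{-1}(\tilde y_t)$. By G\aa rding's inequality,
\[
\tfrac12\tfrac{d}{dt}\norm{x}_s^2\le\langle x,Ax\rangle_s+C_R\,\ep\norm{x}_{s+1}^2\le(C_R\,\ep-c)\norm{x}_{s+1}^2+C\norm{x}_s^2 .
\]
Choose $\ep\le c/C_R$, apply Gronwall's lemma, and use that $\Phi_t$ is Lipschitz in $H^s$.
\end{proof}

\subsection{Space discretization}

\begin{lemma}\label{lem:cons}
For every integer $j\ge1$, all large $M$ and all $k\le M$,
\[
\norm{P_Nu_{t_k}-\pi^N_{t_k,t_{k-1}}(P_Nu_{t_{k-1}})}_{s+1}\le C_jN^{-j}.
\]
\end{lemma}

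\begin{proof}
Set $\mathcal R_i(v)=P_Nf_i(v)-I_Nf_i(P_Nv)$, and add $P_NA(v-P_Nv)$ when $i=0$. By (\ref{interp}), the maps $N^j\mathcal R_i:H^{s+j+3}\to H^{s+1}$ and their derivatives are bounded on bounded sets, uniformly in $N$. On $[t_{k-1},t_k]$, consider the system
\[
dy=\sum_i\big(V_i^N(y)+\la N^j\mathcal R_i(v)\big)dB^i,\qquad dv=Au_t\,dt+\sum_if_i(v)\,dB^i,\qquad d\la=0,
\]
in $H^{s+1}\times H^{s+j+3}\times\R$, with $y\in E_N$. We treat $P_NAy$ and the given function $Au_t$ as a drift. Its size and Lipschitz constant on bounded sets are $O(N^2)=o(M)$. By Proposition \ref{prop:flow} and the comment following it, the solution is a uniformly Lipschitz function of its initial value on bounded sets.

Start from $(P_Nu_{t_{k-1}},u_{t_{k-1}},\la)$, so that $v=u$. For $\la=N^{-j}$ we get $y=P_Nu$, and for $\la=0$ we get the Galerkin solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:per}]
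Let $R=2+\sup_t\norm{u_t}_{s+1}$. The fields $N^{-2}V_0^N,V_1^N,\dots,V_m^N$ satisfy the assumptions of Proposition \ref{prop:flow} in the norm $\norm{\cdot}_{s+1}$, uniformly in $N$. The corresponding driver $(N^2t,B_t)$ has size $O(N^2/M+M^{-\ga})=O(M^{-\ga})$ on one step. So a Galerkin solution started from $\norm{y}_{s+1}\le R$ moves by $O(M^{-\ga})$ in $H^{s+1}$ during one step, and by (\ref{as}),
\[
\norm{\pi^N_{t_k,t_{k-1}}(y)-\cE_{V^N}(y,\hat g_k)}_{s+1}\le C\big(M^{-(L+1)\ga}+N^{2L}M^{-K'}\big).
\]
Choose $L$, and then $K'$, so that this is $O(M^{-K-2})$. For large $j$, the error in Lemma \ref{lem:cons} and $\norm{I_N\psi-P_N\psi}_{s+1}$ are also $O(M^{-K-2})$.

Let $M$ be large. We prove by induction on $k$ that the Galerkin solutions started at times $t_l\le t_k$, from $P_Nu_{t_l}$ or from $\hat u_l$, all stay in the ball of radius $R$ of $H^{s+1}$ up to time $t_k$. This is clear for $k=0$.

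If it holds for $k$, then Lemma \ref{lem:stab} and a telescopic sum show that at time $t_k$ all these solutions are within $CM^{-K-1}$ of $P_Nu_{t_k}$ in $H^s$. By (\ref{interp}), they are within $CNM^{-K-1}=o(1)$ of it in $H^{s+1}$. The one-step bounds then give the assertion for $k+1$.

In particular $\norm{\hat u_k-P_Nu_{t_k}}_s\le CM^{-K-1}$ for all $k$, and (\ref{interp}) bounds $u_{t_k}-P_Nu_{t_k}$. The finitely many remaining values of $M$ are absorbed in $C_\omega$.
\end{proof}

\section{Dirichlet case}\label{s:dir}

We assume (D), fix a sample of $\BB$, and write $\norm{\cdot}$ for the supremum norm. The solution need not be smooth at the boundary. We rely instead on the fact that $S_t$ is a sub-Markov kernel: it is positive and $S_t1\le1$.

\subsection{A uniform control}

\begin{lemma}\label{lem:comp}
For every $R\ge1$ there are $\ep,C>0$ with the following property. Let $\mathcal S_1,\dots,\mathcal S_l$ be sub-Markov kernels. Let $\Phi_k,\Psi_k:\R\to\R$ be $\ep$-close to the identity in $C^3$, with $\Phi_0=\Psi_0=\id$. Suppose that the functions
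\[
v_k=\Phi_k\circ\Phi_{k-1}^{-1}(\mathcal S_kv_{k-1}),\qquad\tilde v_k=\Psi_k\circ\Psi_{k-1}^{-1}(\mathcal S_k\tilde v_{k-1})+r_k,
\]
as well as $v_0$ and $\tilde v_0$, are bounded by $R$. Then
\[
\norm{v_l-\tilde v_l}\le C\Big\{\norm{v_0-\tilde v_0}+\max_k\norm{\Phi_k-\Psi_k}_{C^2}+\sum_{k\le l}\norm{r_k}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_k$ be $C_0$ times the expression in braces, with the sum stopped at $k$, where $C_0$ is a large absolute constant. We may assume that $\Delta_l$ is small in terms of $R$. On $I=[-R-1,R+1]$, set
\[
\Theta_k(x)=x+\Delta_k\big(1+(R+1)^2-x^2\big),\qquad\beta_k=\Phi_k\circ\Theta_k\circ\Psi_k^{-1}.
\]
Then $1/2\le\Theta_k'\le2$ on $I$. With the notation $\mathcal N\Phi=\Phi''/\Phi'$, we have on $I$
\[
\mathcal N(\Phi_k\circ\Theta_k)=(\mathcal N\Phi_k)(\Theta_k)\,\Theta_k'+\mathcal N\Theta_k\le\mathcal N\Phi_k+C_R\,\ep\Delta_k-\Delta_k\le\mathcal N\Psi_k,
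\]
provided that $C_R\,\ep\le1/2$ and $C_0$ is large. Hence $\beta_k$ is concave on $[-R,R]$. Also $\beta_k(0)\ge0$, because $\Psi_k^{-1}(0)+\Delta_k\ge\Phi_k^{-1}(0)$.

We claim that $v_k\le\beta_k(\tilde v_k)$. This is clear for $k=0$. If it holds for $k-1$, Jensen's inequality, with the missing mass placed at $0$, gives $\mathcal S_kv_{k-1}\le\beta_{k-1}(\mathcal S_k\tilde v_{k-1})$. Therefore
\[
v_k\le\Phi_k\circ\Theta_{k-1}\circ\Psi_k^{-1}(\tilde v_k-r_k)\le\beta_k(\tilde v_k),
\]
since $\Theta_k-\Theta_{k-1}\ge C_0\norm{r_k}$ on $I$. Thus $v_l-\tilde v_l\le C\Delta_l$. Conjugating by $x\mapsto-x$ gives the opposite bound.
\end{proof}

\subsection{Time and space discretization}

\begin{proof}[Proof of Theorem \ref{thm:dir}]
Let $\phi_{t,s}$ be the flow of $dy=\sum f_i(y)\,dB^i$ on $\R$. For a partition $\Pi=(s_k)$ of $[0,1]$, consider the splitting scheme
\[
u^\Pi_0=\psi,\qquad u^\Pi_{s_k}=\phi_{s_k,s_{k-1}}(S_{s_k-s_{k-1}}u^\Pi_{s_{k-1}}).
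\]
The flow is increasing, and $S_tv\le\max(\sup v,0)$. By induction, $u^\Pi_{s_k}$ is at most the largest of $\phi_{s_k,0}(\norm{\psi})$ and the $\phi_{s_k,s_j}(0)$, $j<k$. Together with the symmetric lower bound, this gives $\norm{u^\Pi_{s_k}}\le R_0$, with $R_0$ independent of $\Pi$.

\smallskip
\emph{Step 1: time discretization.} Let $\Pi'$ refine $\Pi$, and let $\underline t$ be the last point of $\Pi$ not exceeding $t$. On a short interval starting at $s\in\Pi$, both schemes have the form of Lemma \ref{lem:comp} on the grid $\Pi'$, with the maps $\phi_{t,s}$ and $\phi_{\underline t,s}$ respectively. By Proposition \ref{prop:flow}, these maps differ by $O(|\Pi|^\ga)$ in $C^2$. For $|\Pi|$ small, a bounded number of such intervals covers $[0,1]$. Hence
\begin{equation}\label{split}
\max_{t\in\Pi}\norm{u_t^\Pi-u_t^{\Pi'}}\le C|\Pi|^\ga .
\end{equation}

The same bound holds, uniformly, for the dyadic interpolations $B^\eta$. For such a driver, $u^{\Pi'}$ converges in $L^2(0,1)$ to the mild solution as $|\Pi'|\to0$. Indeed, the mild solution is continuous in $L^2$, so it satisfies a step of length $h$ up to an error $o(h)$, and the step is $(1+C_\eta h)$-Lipschitz in $L^2$. Thus (\ref{split}) holds for $B^\eta$ with the mild solution in place of $u^{\Pi'}$.

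As $\eta\to0$, the flows converge uniformly. So do the splitting schemes, uniformly over partitions with a bounded number of points. It follows that the mild solutions form a Cauchy family in the supremum norm, and that their limit $u$ satisfies $\max_{t\in\Pi}\norm{u_t-u_t^\Pi}\le C|\Pi|^\ga$.

\smallskip
\emph{Step 2: the scheme (\ref{sch:dir}).} Take $\Pi=(t_k)$, and write $\hat u_k=\phi_{t_k,t_{k-1}}(S_{1/M}\hat u_{k-1})+r_k$. By Proposition \ref{prop:flow} and (\ref{as}),
\[
\norm{r_k}\le C\big(M^{-(L+1)\ga}+M^{-K'}+\norm{S_{1/M}(\id-P_N)\hat u_{k-1}}\big).
\]
The $j$-th eigenvalue of $-A$ is comparable to $j^2$, and its normalized eigenfunction is $O(j)$ by Sobolev embedding. So the last term is at most $C\norm{\hat u_{k-1}}\sum_{j>N}je^{-cj^2/M}$, and this sum is smaller than any power of $1/M$.

Choose $(L+1)\ga\ge2$ and $K'=2$. For large $M$, the bound $\norm{\hat u_{k-1}}\le R_0+1$ implies $\norm{r_k}\le CM^{-2}$ and $\norm{\hat u_k}\le R_0+2$. As long as it holds, Lemma \ref{lem:comp} with $\Phi=\Psi$, used on a bounded number of intervals, gives $\norm{\hat u_k-u^\Pi_{t_k}}\le C/M$. This restores the bound $R_0+1$, so the estimate holds for all $k$. Step 1 completes the proof.
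\end{proof}

\section{Appendix A}

\begin{proof}[Proof of Lemma \ref{lem:subm}]
On $(0,\tau/2)$, choose a measurable $\dot y$ with values in $\{0,\pm e_1,\dots,\pm e_m\}$ which takes each of these values on a set of positive measure in every subinterval. Extend it by $\dot y_{\tau-t}=-\dot y_t$, so that $y\in W_0^{1,1}$. Set $\Sig_t=\Sig_{0,t}(y)$. The derivative of $\Sig_\tau$ in a direction $h\in W_0^{1,1}$ is
\[
\Big(\int_0^\tau\Ad_{\Sig_t}\dot h_t\,dt\Big)\Sig_\tau .
\]
The integral belongs to $\fh$. Since $x\mapsto\exp(\tau e_0+x)$ is a diffeomorphism from $\fh$ onto the coset $(\exp\fh)\Sig_\tau$, it is enough to prove that these integrals span $\fh$.

Let $\mu$ be a linear form on $\fg$ that vanishes on all of them. Let $\mathcal C$ be the space of $v\in\fg$ for which $t\mapsto\mu(\Ad_{\Sig_t}v)$ is constant. As $\dot h$ is an arbitrary function with zero mean, $e_1,\dots,e_m\in\mathcal C$. For $v\in\mathcal C$, differentiation gives
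\[
\mu\big(\Ad_{\Sig_t}[e_0+\dot y_t,v]\big)=0\qquad\text{for almost every }t.
\]
By the choice of $\dot y$ and by continuity, $\mu(\Ad_{\Sig_t}[e_j,v])=0$ for all $t$ and all $j=0,\dots,m$. Thus $[e_j,v]\in\mathcal C$ and $\mu([e_j,v])=0$. By induction, $\mu$ vanishes on the brackets $[e_{j_1},[\dots,[e_{j_k},e_i]]]$ with $k\ge1$ and $i\ge1$. These brackets span $\fh$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Use the coordinate $x\in\fh$ on the coset $\exp(a+\fh)$. For $z\in\fh$, the flow $g\mapsto ge^{tz}$ preserves this coset. By the Campbell--Hausdorff formula, it is generated by a vector field $\mathcal L_z=\sum_\alpha z_\alpha\mathcal L_\alpha$, where the coefficients of $\mathcal L_\alpha$ are fixed polynomials in $(a,x)$ of degree at most $L$.

Write $\chi_\sigma=\chi(\fd/\sigma)$ and $\varphi_t(x)=\varphi(e^{a+x}e^{tz})$. Then
\begin{equation}\label{deriv}
\frac{d^k}{dt^k}\E[\chi_\sigma\,\varphi(ge^{tz})]=\E\big[\chi_\sigma\,(\mathcal L_z^k\varphi_t)(P(\theta))\big].
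\end{equation}
At $t=0$ this is a homogeneous polynomial of degree $k$ in $z$. We take for $T$ the Taylor polynomial of order $q-1$. It remains to bound (\ref{deriv}) for $k=q$.

Say that $\fd$ is the minor in the variables $\theta_1,\dots,\theta_D$. By Cramer's rule, on $\{\fd\ne0\}$ there are vector fields
\[
\tilde{\mathcal L}_\alpha=\fd^{-1}\sum_{l\le D}p_{\alpha l}(\theta)\,\partial_{\theta_l}
\]
such that $\tilde{\mathcal L}_\alpha(f\circ P)=(\mathcal L_\alpha f)\circ P$ for all smooth $f$. The polynomials $p_{\alpha l}$ and $\fd$ have degrees bounded in terms of $m,L$, and coefficients at most $C_\nu\Lambda^{D+L}$. Hence, on $\{|\fd|\ge\sigma\}$, the derivatives of order $k\ge0$ of $\chi_\sigma$ and of the coefficients of $\tilde{\mathcal L}_\alpha$ are bounded by
\[
C_{k,\nu}(\Lambda/\sigma)^{(D+L)(k+1)}(1+|\theta|)^{C_k}.
\]

The Gaussian adjoint of $\tilde{\mathcal L}_z$ is $\tilde{\mathcal L}_z^*f=-\tilde{\mathcal L}_zf+(\theta\cdot\tilde{\mathcal L}_z-\operatorname{div}\tilde{\mathcal L}_z)f$. Since $\chi_\sigma$ vanishes on $\{|\fd|\le\sigma\}$, we may integrate by parts $q$ times, and (\ref{deriv}) becomes
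\[
\E\big[\varphi_t(P(\theta))\,(\tilde{\mathcal L}_z^*)^q\chi_\sigma\big].
\]
Each term of $(\tilde{\mathcal L}_z^*)^q\chi_\sigma$ contains a monomial in $\theta$, the function $\chi_\sigma$ and $q$ coefficients of $\tilde{\mathcal L}_z$, with at most $q$ derivatives in all. As $|\varphi_t|\le1$, we obtain the result with $b=3(D+L)$. The proof for $e^zg$ is the same.
\end{proof}

\section{Appendix B: Implementation}

\subsection{The table}

\begin{proof}[Proof of Lemma \ref{lem:table}]
We first recall Carath\'eodory's reduction. Consider a probability measure with $k$ atoms and a list of $l$ functions, one of which is the constant $1$. If $k>l$, Gaussian elimination gives a nonzero signed measure on $l+1$ of the atoms which annihilates all the functions. Subtracting a suitable multiple of it removes an atom and keeps the weights nonnegative. Once the functions have been evaluated at the atoms, $O(kl^3)$ operations thus give a probability measure on at most $l$ of the original atoms, with the same integrals.

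Next we construct a probability measure $\mathcal Q$ on $\R^n$ with the standard Gaussian moments up to order $QL$. Start from a fixed Gauss--Hermite rule on $\R$ which is exact to that order. Add one coordinate at a time, taking the product with this rule and reducing with respect to the monomials of degree at most $QL$. The result has at most $(n+1)^{QL}$ atoms, and the cost is polynomial in $n$.

Let $\cT_0$ be the Dirac mass at $F_0$. Given $\cT_j$, take the image of $\cT_j\otimes\cT_j\otimes\mathcal Q$ under the map $(F_j,F_j',\zeta)\mapsto F_{j+1}$ of (\ref{rec}). Reduce it with respect to the monomials of degree at most $Q$ on $\mathcal P$, and call the result $\cT_{j+1}$.

The coefficients of $F_{j+1}$ are bilinear in those of $F_j$ and $F_j'$, and are polynomials of degree at most $L$ in $\zeta$. A monomial of degree at most $Q$ in $F_{j+1}$ therefore has degree at most $Q$ in each of $F_j,F_j'$, and at most $QL$ in $\zeta$. By induction, $\cT_j$ has the moments of $F_j$ up to order $Q$. The reduction only discards atoms, so those of $\cT:=\cT_\ell$ are admissible.

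Finally, $\dim\mathcal P=O(n^L)$, and each $\cT_j$ has at most $(1+\dim\mathcal P)^Q$ atoms. An atom is stored through its coefficients; the underlying path is not needed. The maps $a_j,b_j$ come from Gaussian conditioning in independent components of dimension two. So each of the $\ell\le\rho$ stages has a cost polynomial in $n=O(\rho^2)$.
\end{proof}

\subsection{Operation count}

One transition of the chain, one draw from $\cT$, one evaluation of an atom and one product in $T^L$ together cost $O(\rho^C)$. The sampling algorithm therefore costs $O(MJ\rho^C)=O(M^{1+\delta})$.

A step of (\ref{sch:rde}) costs $O(1)$. A step of (\ref{sch:per}) consists of a bounded number of pointwise operations on the interpolation grid, discrete Fourier transforms and multiplications by the matrix of $P_NA$. It costs $O(N^{2d})=O(M^{\delta/2})$. This proves the cost bounds in Theorem \ref{thm:main}, Corollary \ref{cor:rde} and Theorem \ref{thm:per}.

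\end{document}
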